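\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\Was}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}

\title{Bounded-error couplings of random walks with Brownian motion and the exact rate in Donsker's theorem in $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The uniform distance between a non-Gaussian random walk and a Brownian motion grows at least logarithmically under every coupling. We determine when the distance at individual times can stay bounded. For $1<p<\infty$, a walk with standardized steps $X$ admits a coupling with $\sup_k\E|S_k-W(k)|^p<\infty$ if and only if $\E X^3=0$ and $|X|^{p+2}/\log(e+|X|)$ is integrable. No smoothness of the step distribution is required. For steps with a finite moment of some order above three, we also find the exact order of the Wasserstein distance in Donsker's theorem on $L_p[0,1]$. The proofs combine a multiscale transport of the increments with a method that gives any walk a Gaussian component at bounded cost. As an application, we show that in the stochastic geyser problem with $L_p$-bounded errors, nothing beyond three moments is identifiable.
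\end{abstract}

\section{Introduction}

Let $X,X_1,X_2,\ldots$ be iid with mean zero and variance one, and let $S_k=X_1+\ldots+X_k$. Donsker's theorem states that the polygonal process
\[
\widehat S_n(u)=n^{-1/2}\left(S_{\lfloor un\rfloor}+(un-\lfloor un\rfloor)X_{\lfloor un\rfloor+1}\right),\qquad u\in[0,1],
\]
converges in distribution to a standard Brownian motion $W$. For $1<p<\infty$, we measure the speed of convergence by the Wasserstein distance on $L_p[0,1]$,
\[
\Was_p(n)=\inf\left(\E\int_0^1|\widehat S_n(u)-W(u)|^p\,du\right)^{1/p},
\]
where the infimum runs over all couplings. This distance bounds $|\E F(\widehat S_n)-\E F(W)|$ for every $1$-Lipschitz functional $F$ on $L_p[0,1]$. A polygon with $n$ equally spaced knots cannot approximate $W$ to higher order than $n^{-1/2}$. Attaining this rate means that the unscaled walk stays, on average, at a bounded distance from a Brownian motion.

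For which walks is this possible? At a single time, the answer is well understood. \citet{Rio} for $p\le2$ and \citet{Bobkov} for all $p$ showed that, for each fixed $k$, there is a coupling with
\begin{equation}\label{eq:rio}
\E|S_k-W(k)|^p\le C_p\,\E|X|^{p+2};
\end{equation}
see \citet{Bonis} for random vectors. These couplings depend on $k$. For whole paths, \citet{KMT} achieved $\max_{k\le n}|S_k-W(k)|=O(\log n)$ under an exponential moment; see also \citet{Chatterjee}. This gives $\Was_p(n)=O(n^{-1/2}\log n)$. In the uniform norm the logarithm is unavoidable unless $X$ is Gaussian \citep{Bartfai}. If only the moment in \eqref{eq:rio} is finite, the inequality of \citet{Sakhanenko} gives $\Was_p(n)=O(n^{-1/2+1/(p+2)})$.

Other approaches work directly with distances on path space. Stein's method gives rates for smooth functionals \citep{Barbour}, and the rate $n^{-1/6}\log n$ for Lipschitz functionals in the uniform norm \citep{CD}. For the telegraph process and the quadratic integral cost used here, \citet{BL} obtained a bound of order $n^{-1/4}\sqrt{\log n}$. To our knowledge, the order of $\Was_p(n)$ has not been determined even for the simple random walk, nor has it been decided whether one coupling can satisfy \eqref{eq:rio} for all $k$.

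We settle both questions. A coupling with $\sup_k\E|S_k-W(k)|^p<\infty$ exists if and only if $\Was_p(n)=O(n^{-1/2})$, and this happens if and only if
\begin{equation}\label{eq:criterion}
\E\,\frac{|X|^{p+2}}{\log(e+|X|)}<\infty\qquad\text{and}\qquad\E X^3=0.
\end{equation}
If $\E X^3=0$, then \eqref{eq:rio} holds for all $k$ on one probability space. More generally, if $\E|X|^{3+\epsilon}<\infty$ for some $\epsilon>0$, then
\begin{equation}\label{eq:order}
\sqrt n\,\Was_p(n)\;\asymp\;1+|\E X^3|\sqrt{\log n}+\left(\E\left[|X|^p\Big(n\wedge\frac{X^2}{\log(e+|X|)}\Big)\right]\right)^{1/p}.
\end{equation}
The last term has a simple meaning. A Brownian motion can imitate a polynomially rare jump of size $x$ within time $x^2/\log x$, and during this time the error is of order $x$.

Section~\ref{sec:prelim} introduces a distance between step distributions based on stationary couplings. Section~\ref{sec:couplings} bounds it for the simple random walk, for steps with a Gaussian component, and for arbitrary bounded steps. The main results follow in Section~\ref{sec:rates}, and Section~\ref{sec:geyser} draws a statistical consequence. Proofs are deferred to the Appendix.

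\paragraph{Notation}
Throughout, $1<p<\infty$ and $\|Y\|_p=(\E|Y|^p)^{1/p}$. We write $\gamma=\Nor(0,1)$, and $d_p$ for the $p$-Wasserstein distance on $\R$. A law is standardized if it has mean zero and variance one. We set
\[
w(x)=\frac{x^2}{\log(e+|x|)},\qquad R_n(\mu)=\int|x|^p\,(n\wedge w(x))\,\mu(dx).
\]
Constants $c,C>0$ may change from line to line, and $C_p$ depends only on $p$. The relation $a\asymp b$ means $cb\le a\le Cb$.

\section{Preliminaries on stationary couplings}\label{sec:prelim}

Our couplings pass through several intermediate step distributions. We therefore compare two arbitrary laws $\mu,\nu$ on $\R$, whose random walks are denoted by $S$ and $T$.

\begin{definition}
The coupling cost up to time $n$ is
\[
\Delta_n(\mu,\nu)=\inf\Big(\frac1n\sum_{k=1}^n\E|S_k-T_k|^p\Big)^{1/p},
\]
where the infimum runs over all couplings of $S$ and $T$.
\end{definition}

\begin{definition}
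A stationary coupling of $\mu$ and $\nu$ is a stationary sequence $(X_k,Y_k,g_k)_{k\in\Z}$ such that the $X_k$ are iid with law $\mu$, the $Y_k$ are iid with law $\nu$, and
\[
X_k-Y_k=g_k-g_{k-1}.
\]
We denote by $D(\mu,\nu)\in[0,\infty]$ the infimum of $\|g_0\|_p$ over all stationary couplings.
\end{definition}

Since $S_k-T_k=g_k-g_0$, we have $\Delta_n\le2D$. Both quantities are symmetric and nondecreasing in $p$. Both satisfy the triangle inequality, because two couplings can be glued conditionally independently over their common walk, and this preserves stationarity. Applying $x\mapsto ax+b$ to both laws multiplies them by $|a|$. Adding independent copies shows $D(\mu*\mu,\nu*\nu)\le2D(\mu,\nu)$.

We need four further rules. The last one is a variant of the classical fact that tight cocycles are coboundaries \citep{Schmidt}.

\begin{proposition}[Operations on couplings]\label{prop:rules}\leavevmode
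\begin{itemize}
\item[(a)] If $p\ge2$, then finite mixtures with common weights $a_i$ satisfy
\[
D\Big(\sum_ia_i\mu_i,\sum_ia_i\nu_i\Big)\le C_p\Big(\sum_iD(\mu_i,\nu_i)^2\Big)^{1/2}.
\]
\item[(b)] If $\mu,\nu$ are centered, then $D(\mu,\nu)\le D(\mu^{*m},\nu^{*m})+\|S_m\|_p+\|T_m\|_p$ for all $m\geq1$.
\item[(c)] If $\mu_k\to\mu$ weakly, then $D(\mu,\nu)\le\liminf_kD(\mu_k,\nu)$.
\item[(d)] For $n$ along a subsequence, let $x^n,y^n$ be random vectors in $\R^n$, extended by zero to $\Z$, and let $U_n$ be independent and uniform on $\{1,\ldots,n\}$. Suppose that $(x^n_{U_n+k})_{k\in\Z}$ and $(y^n_{U_n+k})_{k\in\Z}$ converge in distribution to $\mu^{\otimes\Z}$ and $\nu^{\otimes\Z}$. Then
\[
D(\mu,\nu)^p\le\liminf_n\frac1n\sum_{k=1}^n\E\Big|\sum_{i=1}^k(x^n_i-y^n_i)\Big|^p.
\]
In particular, $D\le\liminf_n\Delta_n$.
\end{itemize}
\end{proposition}

\section{Couplings with bounded error}\label{sec:couplings}

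\subsection{The simple random walk}

The dyadic construction of \citet{KMT} couples the midpoint of each block given its endpoints. For a lattice walk, this causes a rounding error of order one at every scale, which is passed on to the whole block. We keep the dyadic blocks, but confine each rounding error to a short window around the midpoint. The costs of the scales then become summable.

\begin{theorem}\label{thm:srw}
If $\rho$ is uniform on $\{-1,1\}$, then $D(\rho,\gamma)\le C_p$.
\end{theorem}

We mostly use this result to modify a Bernoulli part of a law, in the sense of \citet{McDonald}. Suppose that $\mu$ has atoms of mass at least $q$ at $c-h$ and $c+h$, and let $\widetilde\mu=\mu-q(\delta_{c-h}+\delta_{c+h})+2q\,\Nor(c,h^2)$. Then $\mu$ and $\widetilde\mu$ have the same first three moments. Proposition~\ref{prop:rules}(a), applied with exponent $p\vee2$, gives
\begin{equation}\label{eq:part}
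D(\mu,\widetilde\mu)\le C_p\,h.
\end{equation}

The proof of Theorem~\ref{thm:srw} rests on the following smoothing estimate.

\begin{lemma}\label{lem:smooth}
Let $H$ be a finite sum of independent symmetric variables bounded by $2$, and let $v$ be its variance. Let $\zeta\sim\Nor(0,s)$ be independent of $H$, with $s\ge8p$. Then
\[
d_p\big(\mathrm{law}(\zeta+H),\,\Nor(0,s+v)\big)\le C_p\,s^{-1/2}.
\]
\end{lemma}

\subsection{Steps with a Gaussian component}

Suppose that a positive fraction of the steps is Gaussian. Any other step $y$ can then be spread over about $w(y)$ Gaussian neighbors. The likelihood ratio of this shift has $L_p$ norm at most a small power of $|y|$. After spreading, we can move one step distribution to the other along a flow whose velocity is an explicit sum over dyadic scales.

\begin{theorem}\label{thm:gauss}
Let $\mu,\nu$ have equal means and variances, and put $\kappa=\int x^3\,d(\nu-\mu)$. Suppose that $\mu\ge\pi\Nor(0,\sigma^2)$, $\nu\ge\pi\Nor(0,\sigma^2)$ and $\int|x|^{3+\epsilon}\,d(\mu+\nu)\le M$ for some $\pi,\sigma,\epsilon>0$. Then for all $n\ge1$,
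\begin{equation}\label{eq:upper}
\Delta_n(\mu,\nu)\le C\left(1+|\kappa|\sqrt{\log n}+R_n(\mu)^{1/p}+R_n(\nu)^{1/p}\right),
\end{equation}
where $C$ depends only on $p,\epsilon,M,\pi,\sigma$.
\end{theorem}

Hermite expansions of a velocity field were used by \citet{Bonis} to bound Wasserstein distances for a single sum. Here the norm is an average over all partial sums, and the velocity has to be localized in time at each scale.

\subsection{Arbitrary bounded steps}

A singular law need not have a Bernoulli part or a Gaussian component. We reach such laws through Gauss quadrature rules on successively finer partitions.

\begin{theorem}\label{thm:bounded}
If $\mu$ and $\nu$ are supported in a common interval of length $a$ and have the same first three moments, then $D(\mu,\nu)\le C_p\,a$.
\end{theorem}

\section{Rates in the functional central limit theorem}\label{sec:rates}

Theorem~\ref{thm:bounded} allows us to replace the central part of any step distribution by two atoms. By \eqref{eq:part}, these yield a Gaussian component, so that Theorem~\ref{thm:gauss} applies. The resulting bound is sharp.

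\begin{theorem}\label{thm:order}
Let $X$ be standardized with $\E|X|^{3+\epsilon}\le M$ for some $\epsilon>0$. Then \eqref{eq:order} holds for all $n\ge1$, with constants depending only on $p,\epsilon,M$.
\end{theorem}

The characterization of the fastest rate needs no prior assumption beyond finite variance.

\begin{theorem}\label{thm:criterion}
For standardized $X$, the following are equivalent.
\begin{itemize}
\item[(i)] Condition \eqref{eq:criterion} holds.
\item[(ii)] There are a coupling of $S$ and $W$ and a stationary sequence $(g_k)$ such that $\E|g_0|^p<\infty$ and $S_k-W(k)=g_k-g_0$ for all $k\geq0$.
\item[(iii)] There is a coupling with $\sup_k\E|S_k-W(k)|^p<\infty$.
\item[(iv)] $\Was_p(n)=O(n^{-1/2})$.
\end{itemize}
If these conditions fail, then $\frac1n\sum_{k\le n}|S_k-W(k)|^p\to\infty$ almost surely under every coupling, and in probability under every sequence of couplings.
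\end{theorem}

By the last statement, \eqref{eq:criterion} also characterizes the rate $n^{-1/2}$ in the Kantorovich--Rubinstein distance on $L_p[0,1]$. Under a full moment of order $p+2$, we obtain the pathwise form of \eqref{eq:rio}.

\begin{theorem}\label{thm:rio}
Let $X$ be standardized with $\E X^3=0$ and $\E|X|^{p+2}<\infty$. Then there is a coupling with
\[
\sup_{k\ge1}\E|S_k-W(k)|^p\le C_p\,\E|X|^{p+2}.
\]
\end{theorem}

\begin{example}
For the simple random walk, and for every bounded symmetric step distribution, $\Was_p(n)\asymp n^{-1/2}$. For standardized exponential or Poisson steps, the skewness gives $\Was_p(n)\asymp\sqrt{\log n/n}$ as $n\to\infty$.
\end{example}

\begin{example}
Let $X$ follow a standardized Student distribution with $\alpha>3\vee p$ degrees of freedom. The two terms in $n\wedge w(x)$ balance at $|x|\asymp\sqrt{n\log n}$. Hence, as $n\to\infty$,
\[
\Was_p(n)\asymp
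\begin{cases}
n^{-1/2},&\alpha>p+2,\\
n^{-1/2}(\log\log n)^{1/p},&\alpha=p+2,\\
n^{-(\alpha-2)/(2p)}(\log n)^{-(\alpha-p)/(2p)},&\alpha<p+2.
\end{cases}
\]
\end{example}

\section{Relation to the stochastic geyser problem}\label{sec:geyser}

In R\'enyi's stochastic geyser problem, one observes $S_k+\varepsilon_k$ for all $k\ge1$ and wants to recover the step distribution. The errors $\varepsilon_k$ may depend on the walk in an arbitrary way. \citet{Bartfai} showed that recovery is possible if the steps have an exponential moment and $\varepsilon_k=o(\log k)$ almost surely. The answer changes if the errors are instead bounded in $L_p$.

\begin{proposition}\label{prop:geyser}
Let $\mu,\nu$ be standardized with $\int|x|^pw(x)\,d(\mu+\nu)<\infty$. Their walks admit a coupling with $\sup_k\E|S_k-T_k|^p<\infty$ if and only if their third moments agree.
\end{proposition}

If the third moments agree, the error-free observation of $T$ is also an observation of $S$ with $L_p$-bounded errors, so no test can separate the two laws. If they differ, no distribution of observations is compatible with both laws, since gluing over the observations would contradict the proposition.

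\section{Discussion}

Our couplings are obtained by compactness and depend on $p$. We do not know whether the sequence $g$ in Theorem~\ref{thm:criterion} can be given an exponential moment when $X$ has one and $\E X^3=0$. Such a result would contain the logarithmic bound of \citet{KMT}. The present flow does not give it, because its velocity has lognormal tails.

The endpoint $p=1$ is not covered. There, the integrability condition in \eqref{eq:criterion} no longer guarantees a third moment, so the criterion has to take another form. The restriction to real-valued steps enters mainly through Theorem~\ref{thm:bounded}, whose proof combines $2^k$ independent errors of size $2^{-k}$. In higher dimensions there are too many cells for this argument.

\appendix
\section{Proofs}

\subsection*{Two transport tools}

\begin{lemma}\label{lem:flow}
Let $(Z_t,V_t)$, $t\in[0,1]$, be random elements of $\R^N\times\R^N$ whose law depends measurably on $t$. Suppose that
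\[
\E f(Z_t)-\E f(Z_0)=\int_0^t\E\langle\nabla f(Z_s),V_s\rangle\,ds
\]
for all $t$ and all $f\in C_c^\infty(\R^N)$. Then, for any norm $|\cdot|_*$, there is a coupling of $Z_0$ and $Z_1$ with $\E|Z_1-Z_0|_*^p\le\int_0^1\E|V_t|_*^p\,dt$.
\end{lemma}

\begin{proof}
Assume that the right side is finite, and choose a Borel version of $v_t(z)=\E(V_t\,|\,Z_t=z)$. The laws $P_t$ of $Z_t$ are weakly continuous, solve $\partial_tP_t+\operatorname{div}(v_tP_t)=0$, and satisfy $\iint|v_t|^p\,dP_t\,dt<\infty$. Under these three conditions, the superposition principle \citep[Thm.~8.2.1]{AGS} provides a random absolutely continuous path with $z_t\sim P_t$ and $\dot z_t=v_t(z_t)$ for almost every $t$. Jensen's inequality gives the claim.
\end{proof}

For $\xi\sim\gamma$, let $\mathcal E(u)=e^{u\xi-u^2/2}$, and let $\mathcal T(u)=1+u\xi+u^2(\xi^2-1)/2$ be its quadratic Taylor polynomial. Then
\begin{equation}\label{eq:hermite}
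\|\mathcal T(u)\|_p\le C_p(1+u^2),\qquad
\|\mathcal E(u)-\mathcal T(u)\|_p\le C_p\,(u^2\wedge|u|^3)\,e^{pu^2/2}.
\end{equation}
For $|u|\le1$, the second bound follows from Taylor's formula, as $\mathcal E'''$ is bounded in $L_p$ on $[-1,1]$. For $|u|>1$, it follows from $\|\mathcal E(u)\|_p=e^{(p-1)u^2/2}$.

\subsection*{Proof of Proposition \ref{prop:rules}: Operations on couplings}

(a) Take independent stationary couplings $(X^i,Y^i,g^i)$ of $\mu_i$ and $\nu_i$. Center each $g^i$, which at most doubles its norm. Let $(A_k)$ be independent iid labels with $P(A_k=i)=a_i$. Define $N_i:\Z\to\Z$ by $N_i(0)=0$ and $N_i(k)-N_i(k-1)=\one(A_k=i)$. Set $(X_k,Y_k)=(X^i_{N_i(k)},Y^i_{N_i(k)})$ on $\{A_k=i\}$, and $g_k=\sum_ig^i_{N_i(k)}$. This is a stationary coupling of the mixtures. Since $g_0=\sum_ig_0^i$, the Marcinkiewicz--Zygmund inequality gives the bound.

(b) Take a stationary coupling of $\mu^{*m}$ and $\nu^{*m}$. Independently split each step into $m$ steps, according to their conditional law given the sum. Extend $g$ by $g_k-g_{k-1}=X_k-Y_k$, and shift time by an independent uniform element of $\{0,\ldots,m-1\}$. The result is stationary. The bound follows because $\|S_k\|_p\le\|S_m\|_p$ for $k\le m$, and likewise for $T$.

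(c) Suppose that the lower limit is finite, and take nearly optimal stationary couplings along a subsequence attaining it. They are tight in $(\R^3)^\Z$. Every limit point is a stationary coupling of $\mu$ and $\nu$, and $\E|g_0|^p$ is lower semicontinuous.

(d) Let $g^n_k=\sum_{i=1}^k(x_i^n-y_i^n)$ for $1\le k\le n$, and $g^n_k=0$ otherwise. Along a subsequence attaining a finite lower limit, the laws of $(x^n_{U_n+k},y^n_{U_n+k},g^n_{U_n+k})_k$ are tight. Each is within total variation distance $1/n$ of its shift. The identity $x-y=g_k-g_{k-1}$ at index $k$ holds with probability at least $1-|k|/n$. Every limit point is therefore a stationary coupling, and we conclude as in (c). \qed

\subsection*{Proof of Lemma \ref{lem:smooth} and Theorem \ref{thm:srw}: The simple random walk}

\begin{proof}[Proof of Lemma \ref{lem:smooth}]
First let $H$ have a single summand, so that $v\le4$. The signed measure $\delta=\Nor(0,v)-\mathrm{law}(H)$ annihilates polynomials of degree at most three. Put $P_t=\Nor(0,s)*(\mathrm{law}(H)+t\delta)$ and $\xi=\zeta/\sqrt s$. A Gaussian shift gives
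\[
\frac d{dt}\int f\,dP_t=\int\E[f(\zeta+y)-f(\zeta)]\,\delta(dy)=\E[f'(\zeta)c(\zeta)],
\]
where $c(\zeta)=\int\!\int_0^1y\,\mathcal E(ay/\sqrt s)\,da\,\delta(dy)$. We may replace $\mathcal E$ by $\mathcal E-\mathcal T$ in this integral. By \eqref{eq:hermite},
\[
\|c(\zeta)\|_p\le C_ps^{-3/2}\int y^4e^{y^2/16}\,|\delta|(dy)\le C_p\,v\,s^{-3/2}.
\]
The law $\mathrm{law}(H)+t\delta$ is centered with variance $v$. By Jensen's inequality, the density $r_t$ of $P_t$ with respect to $\Nor(0,s)$ is thus at least $e^{-v/(2s)}\ge1/2$. Lemma~\ref{lem:flow} with $Z_t\sim P_t$ and $V_t=c(Z_t)/r_t(Z_t)$ yields $d_p(P_0,P_1)\le C_pvs^{-3/2}$.

In general, follow Lindeberg and replace the summands one at a time by Gaussians with the same variances $v_i$. Convolution does not increase $d_p$. Since $v_i\le4\le s$, the total cost is at most
\[
C_p\sum_iv_i\,(s+v_1+\ldots+v_{i-1})^{-3/2}\le C_p\,s^{-1/2}.\qedhere
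\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:srw}]
We may assume $p\ge2$. Let $n=2^J$. For $0\le j\le J$, let $P_j$ be the law of the following path on $\{0,\ldots,n\}$. It equals a simple random walk at the multiples of $2^j$, and is filled in between by independent Gaussian random walk bridges. We bound the Wasserstein distance between $P_j$ and $P_{j+1}$ for the norm $(n^{-1}\sum_k|f(k)|^p)^{1/p}$.

Put $\ell=2^j$, and let the two paths agree at the multiples of $2\ell$. It suffices to treat one block $\{0,\ldots,2\ell\}$, conditionally on its total increment $z$. Let $\Lambda(k)=1-|k-\ell|/\ell$. After subtracting the line $kz/(2\ell)$, the two paths have the laws of
\[
\beta+H\Lambda\qquad\text{and}\qquad\beta+\widetilde H\Lambda.
\]
Here $H$ has the law of $S_\ell-z/2$ given $S_{2\ell}=z$, and $\widetilde H\sim\Nor(0,\ell/2)$. The independent path $\beta$ is a standard Gaussian vector in the space of functions vanishing at $0,\ell,2\ell$, with squared norm $\sum_k(f(k)-f(k-1))^2$.

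\underline{The midpoint.} We have $H=2K-t$, where $t=\ell+z/2$ and $P(K=k)$ is proportional to $\binom\ell k\binom\ell{t-k}$. The generating polynomial of $K$ has all its zeros in $(-\infty,0]$ \citep{VM}. Indeed, its value at $u$ is a positive multiple of the derivative of order $2\ell-t$ of $x\mapsto(x+u)^\ell(x+1)^\ell$ at $0$. By the Gauss--Lucas theorem, this cannot vanish for other $u$.

As $K$ is symmetric about $t/2$, the nonzero roots are invariant under inversion. The polynomial is therefore a monomial times factors $u+1$ and $u^2+au+1$ with $a\ge2$. Hence $H$ is a sum of independent symmetric variables bounded by $2$. Its variance is $v=(\ell^2-z^2/4)/(2\ell-1)$, so that $|v-\ell/2|\le1+z^2/\ell$.

\underline{The window.} Let $b=\lfloor\ell^{1/(2p)}\rfloor$, and suppose that $b\ge16p$. Put $\lambda(k)=(1-|k-\ell|/b)_+$. The function $\Lambda-\lambda$ vanishes at $0,\ell,2\ell$ and has squared norm $2/b-2/\ell$. Thus $\beta=\beta'+\zeta(\Lambda-\lambda)$, where $\zeta$ is centered Gaussian with variance in $[b/2,b]$ and is independent of $\beta'$. Consequently,
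\[
\beta+H\Lambda=\beta'+(\zeta+H)\Lambda-\zeta\lambda.
\]
Represent the second path in the same way, with the same $\beta'$ and a copy $\widetilde\zeta$ of $\zeta$. Given $z$, couple $(\zeta,H)$ and $(\widetilde\zeta,\widetilde H)$ so that $\zeta+H$ and $\widetilde\zeta+\widetilde H$ are optimally coupled. Lemma~\ref{lem:smooth} and a comparison of the Gaussian variances give
\[
\|\zeta+H-\widetilde\zeta-\widetilde H\|_p\le C_p\big(b^{-1/2}+\ell^{-1/2}\|1+z^2/\ell\|_p\big)\le C_p\,b^{-1/2}.
\]
The remaining difference $(\zeta-\widetilde\zeta)\lambda$ is supported on a fraction at most $b/\ell$ of the block. The distance between $P_j$ and $P_{j+1}$ is therefore at most
\[
C_p\big(b^{-1/2}+b^{1/2}(b/\ell)^{1/p}\big)\le C_p\,2^{-j/(4p)}.
\]
The number of levels with $b<16p$ is bounded in terms of $p$. At these levels, any coupling with the same block totals costs at most $C_p$.

Finally, couple $P_J$ with the Gaussian walk by using the same bridge. The cost is at most $d_p(\rho^{*n},\Nor(0,n))$. This is bounded by $C_p$, by Lemma~\ref{lem:smooth} with $s=8p$ and the triangle inequality. Since $P_0$ is the simple random walk, summation gives $\Delta_n(\rho,\gamma)\le C_p$. Now apply Proposition~\ref{prop:rules}(d).
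\end{proof}

\subsection*{Proof of Theorem \ref{thm:gauss}: Multiscale transport}

Rescaling changes $R_n$ by bounded factors, so we take $\sigma=1$. We may assume that $R=1+R_n(\mu)+R_n(\nu)$ is finite.

Let $\tau$ be the law of $(\rho_1+\rho_2)/\sqrt2$ for independent signs $\rho_1,\rho_2$. In both $\mu$ and $\nu$, replace a component $\frac\pi2\gamma$ by $\frac\pi2\tau$. This preserves three moments, and costs at most $C_p$ by Theorem~\ref{thm:srw} and Proposition~\ref{prop:rules}(a). With $a=\pi/2$, we may thus assume
\[
\mu=a\gamma+(1-a)\eta_0,\qquad\nu=a\gamma+(1-a)\eta_1,\qquad\eta_0(\{0\})\wedge\eta_1(\{0\})\ge\pi/4.
\]
Put $\delta=\eta_1-\eta_0$ and $\eta_t=\eta_0+t\delta$. Then $\delta$ annihilates $1,y,y^2$, and $\kappa'=\int y^3\,d\delta=\kappa/(1-a)$. Also $\int|y|^p\,d\eta_t\le CR$, since $w(y)\ge1$ for $|y|\ge2$.

\underline{Cells.} Generate each walk from its mixture representation, and cut the steps into cells ending at the Gaussian steps. Choose $N=2^J\in[n,2n)$. The first $N$ cells contain at least $n$ steps. Their lengths $L=(L_1,\ldots,L_N)$ are iid geometric, and we use the same $L$ for both walks. Let $G\in\R^N$ be the vector of Gaussian steps. Denote the other steps by $y_i$, and let $r(i)$ be the cell containing step $i$. For $t\in[0,1]$, we let the $y_i$ be iid with law $\eta_t$ given $L$, and independent of $G$. On $\R^N$ we use the norm
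\[
|v|_*^p=\frac1N\sum_{q=1}^NL_q\,|v_1+\ldots+v_q|^p.
\]

For $0\le j\le J$, let $e_{r,j}\in\R^N$ be the uniform probability vector on the dyadic block of $2^j$ cells containing $r$. For $j>J$, let $e_{r,j}=0$. Set $\theta=1\wedge(\epsilon/2)$ and $A=p/\theta$, and let $j(y)$ be the least $j\ge0$ with $2^j\ge Aw(y)$. The vector of cell sums and its spread version are
\[
\Sigma_t=G+\sum_iy_i\,e_{r(i),0},\qquad Z_t=G+\sum_iy_i\,e_{r(i),j(y_i)}.
\]

\underline{The cost of spreading.} Fix $q$. The $q$-th partial sum of $e_{r,0}-e_{r,j}$ is bounded by one, and vanishes unless $|r-q|<2^j$. The $q$-th partial sum of $\Sigma_t-Z_t$ is thus bounded by $\sum_r\chi_r$, where
\[
\chi_r=\sum_{i:\,r(i)=r}|y_i|\,\one\big(|r-q|<2^{j(y_i)}\big).
\]
The pairs $(L_r,\chi_r)$ are independent. As $2^{j(y)}\le1+2Aw(y)$, we have for $s\in\{1,p\}$
\[
\sum_r\E\chi_r^s\le C\int|y|^s\big(1+n\wedge w(y)\big)\,\eta_t(dy).
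\]
This is at most $C$ for $s=1$ and at most $CR$ for $s=p$. Moreover, $\E L_q\chi_q^p\le CR$. To the indices $r\ne q$ we apply Rosenthal's inequality for independent nonnegative variables, $\E(\sum\chi_r)^p\le C_p[\sum\E\chi_r^p+(\sum\E\chi_r)^p]$. Averaging over $q$ yields
\begin{equation}\label{eq:spread}
\E|\Sigma_t-Z_t|_*^p\le CR.
\end{equation}

\underline{The velocity.} Condition on $L$, and let $Z_t^i$ be $Z_t$ without the $i$-th summand. Differentiating the product measure gives
\[
\frac d{dt}\E f(Z_t)=\sum_i\int\E\big[f(Z_t^i+y\,e_{r(i),j(y)})-f(Z_t^i)\big]\,\delta(dy).
\]
For a dyadic block $B$ of $2^j$ cells and any $r\in B$, set $d_B=e_{r,j}-e_{r,j+1}$ and $e_{B,s}=e_{r,j+1}+s\,d_B$. Writing $B_j$ for the block of level $j$ containing $r$, we have
\[
f(z+y\,e_{r,j(y)})-f(z)=\sum_{j=j(y)}^J\int_0^1y\,\big\langle\nabla f(z+y\,e_{B_j,s}),d_{B_j}\big\rangle\,ds.
\]
Under the expectation, we remove the shift $y\,e_{B_j,s}$ by a change of variables in $G$. Next, $y_i$ is independent of $(Z_t^i,G)$, and $Z_t=Z_t^i$ on $\{y_i=0\}$. We may therefore replace $Z_t^i$ by $Z_t$ after inserting the factor $\one(y_i=0)/\eta_t(\{0\})$. It follows that $\frac d{dt}\E f(Z_t)=\E\langle\nabla f(Z_t),V_t\rangle$, where
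\begin{align*}
V_t&=\sum_Bn_B\,c_B\,d_B,\qquad n_B=\frac{\#\{i:r(i)\in B,\ y_i=0\}}{\eta_t(\{0\})},\\
c_B&=\int_0^1\!\int_{j(y)\le j}y\exp\Big(y\langle G,e_{B,s}\rangle-\tfrac12y^2|e_{B,s}|^2\Big)\,\delta(dy)\,ds.
\end{align*}
Here $j$ is the level of $B$, and $|\cdot|$ is the Euclidean norm.

The exponential equals $\mathcal E(u)$ with $u=y|e_{B,s}|$ and $\xi=\langle G,e_{B,s}\rangle/|e_{B,s}|$. Since $\delta$ annihilates $y$ and $y^2$, we can write $c_B=\kappa'Q_B+c_B'$, where
\begin{align*}
Q_B&=\frac12\int_0^1\big(\langle G,e_{B,s}\rangle^2-|e_{B,s}|^2\big)\,ds,\\
c_B'&=\int_0^1\Big[\int_{j(y)\le j}y\,(\mathcal E-\mathcal T)(u)\,\delta(dy)-\int_{j(y)>j}y\,\mathcal T(u)\,\delta(dy)\Big]\,ds.
\end{align*}
Note that $|u|\le v:=|y|2^{-j/2}$. If $j(y)\le j$, then $v^2\le\log(e+|y|)/A$, and \eqref{eq:hermite} gives $\|(\mathcal E-\mathcal T)(u)\|_p\le Cv^{2+\theta}(e+|y|)^\theta$. If $j(y)>j$, then $v^2>1/A$, so $\|\mathcal T(u)\|_p\le Cv^{2+\theta}$. As $2\theta\le\epsilon$, we obtain
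\begin{equation}\label{eq:remainder}
\|c_B'\|_p\le C\,2^{-j(1+\theta/2)}.
\end{equation}

\underline{The size of the velocity.} Fix $q$. At each level $j$, at most two vectors $d_B$ have a nonzero $q$-th partial sum, and this sum is bounded by one. The corresponding blocks lie in the block of level $(j+1)\wedge J$ containing $q$. Let $\lambda_j$ be the average of $L_r$ over the latter block. Then $n_B\le C2^j\lambda_j$.

Condition on $L$ and on all $y_i$, so that only $G$ is random. By \eqref{eq:remainder}, the terms $c'_B$ contribute at most $C\sum_j2^{-j\theta/2}\lambda_j$ to the $L_p$ norm of the $q$-th partial sum of $V_t$. For blocks $B,B'$ of levels $j,j'$, we have $0\le\langle e_{B,s},e_{B',s'}\rangle\le2^{-(j\vee j')}$. Since $\operatorname{Cov}(\langle G,e\rangle^2,\langle G,e'\rangle^2)=2\langle e,e'\rangle^2$, the contributing blocks satisfy
\[
n_Bn_{B'}\,|\E Q_BQ_{B'}|\le C\lambda_j\lambda_{j'}\,2^{-|j-j'|}.
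\]
The terms $\kappa'Q_B$ thus contribute at most $C|\kappa|(\sum_{j\le J}\lambda_j^2)^{1/2}$ in $L_2$. The same bound holds in $L_p$, because all moments of a quadratic Gaussian polynomial are equivalent.

The moments of $L_q$ and $\lambda_j$ are bounded uniformly in $q$ and $j$. The inequalities of Cauchy--Schwarz and Minkowski therefore give, without conditioning, $\E|V_t|_*^p\le C(1+|\kappa|\sqrt{J+1})^p$. Applying Lemma~\ref{lem:flow} for each value of $L$, we obtain a coupling with
\begin{equation}\label{eq:flowcost}
\E|Z_1-Z_0|_*^p\le C\big(1+|\kappa|\sqrt{\log n}\big)^p.
\end{equation}

\underline{Return to the walks.} Sample the steps of the two walks from their conditional laws given $(L,Z_0)$ and $(L,Z_1)$. By \eqref{eq:spread} and \eqref{eq:flowcost},
\[
\E|\Sigma_1-\Sigma_0|_*^p\le CR+C|\kappa|^p(\log n)^{p/2}.
\]
Let $\omega_q$ be the sum of the absolute values of all steps of both walks in cell $q$. At a time $k$ in this cell, $T_k-S_k$ differs from the $q$-th partial sum of $\Sigma_1-\Sigma_0$ by at most $\omega_q$. Since $\E L_q\omega_q^p\le CR$ and $N<2n$, summing over the cells proves \eqref{eq:upper}. \qed

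\subsection*{Proof of Theorem \ref{thm:bounded}: Bounded steps}

We may assume $p\ge2$ and $a=1$.

\underline{Laws with at most four atoms.} Center $\mu$ and $\nu$, and let $v\le1/4$ be their common variance. The case $v=0$ is trivial. If $\mu$ has masses $q_i$ at $x_i$, then $v=\sum_{i<j}q_iq_j(x_i-x_j)^2$, and one term is at least $v/6$. For this pair, $q=q_i\wedge q_j$ and $h=|x_i-x_j|/2\le1/2$ satisfy $2qh^2\ge v/12$. Form $\widetilde\mu$ as in \eqref{eq:part}, and construct $\widetilde\nu$ in the same way. It suffices to bound $D(\widetilde\mu,\widetilde\nu)$.

A variable with law $\widetilde\mu$ can be written as $Y+hI\xi$. Here $|Y|\le1$, $I$ is Bernoulli with mean $2q$, $\xi\sim\gamma$ is independent of $(Y,I)$, and $\E Y^2+2qh^2=v$. Its $r$-th absolute moment is at most $C_rv$ for each $r\ge2$. Let $m=\lceil1/v\rceil$, so that $1\le mv\le2$. By Rosenthal's inequality, each moment of $\widetilde\mu^{*m}$ is bounded by a constant depending only on its order.

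The law $\widetilde\mu^{*m}$ is a mixture of Gaussians $\Nor(Y',Q)$ with $Q=h^2(I_1+\ldots+I_m)$, where
\[
\E Q\ge\tfrac1{12},\qquad\operatorname{Var}Q\le\tfrac14\E Q,\qquad\E(Y'^2+Q)\le2.
\]
The Paley--Zygmund inequality gives $P(Q\ge1/24)\ge1/16$, and Markov's inequality gives $P(Y'^2+Q>64)\le1/32$. With probability at least $1/32$, we thus have $|Y'|\le8$ and $1/24\le Q\le64$. Comparing densities shows that $\widetilde\mu^{*m}\ge\pi\Nor(0,1/48)$ for a universal $\pi>0$. The same holds for $\widetilde\nu^{*m}$, which has the same first three moments. Theorem~\ref{thm:gauss} and Proposition~\ref{prop:rules}(d) give $D(\widetilde\mu^{*m},\widetilde\nu^{*m})\le C_p$. Proposition~\ref{prop:rules}(b) completes this case.

\underline{General laws.} Let $\mu,\nu$ be supported in $[0,1]$. For each law $\alpha$ on a compact interval, Gauss quadrature provides a law $\mathcal Q\alpha$ on that interval with at most two atoms and the same first three moments \citep[Sec.~3.4]{Szego}. Put
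\[
\mu_k=\sum_I\mu(I)\,\mathcal Q[\mu(\,\cdot\mid I)],
\]
where $I$ runs over the cells of positive mass in the dyadic partition of mesh $2^{-k}$. Both $\mu_k$ and $\mu_{k+1}$ are mixtures with the weights $\mu(I)$. Their components belonging to $I$ are supported in $\overline I$, have at most four atoms, and share three moments. The first case and Proposition~\ref{prop:rules}(a) give
\[
D(\mu_k,\mu_{k+1})\le C_p\,(2^k4^{-k})^{1/2}=C_p\,2^{-k/2}.
\]
Since $\mu_k\to\mu$ weakly, Proposition~\ref{prop:rules}(c) yields $D(\mu,\mu_0)\le C_p$. Likewise $D(\nu,\nu_0)\le C_p$, and $D(\mu_0,\nu_0)\le C_p$ by the first case. \qed

\subsection*{Proof of Theorem \ref{thm:order}: The exact rate}

\begin{lemma}\label{lem:two}
Let $\mu,\nu$ be standardized with $\int|x|^{3+\epsilon}\,d(\mu+\nu)\le M$, and let $\kappa=\int x^3\,d(\nu-\mu)$. Then \eqref{eq:upper} holds, and
\[
|\kappa|\sqrt{\log n}\le C\big(1+\Delta_n(\mu,\nu)\big).
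\]
Both constants depend only on $p,\epsilon,M$.
\end{lemma}

\begin{proof}
\underline{Upper bound.} Choose $K=K(\epsilon,M)$ such that $\mu([-K,K])\ge1/2$ and the conditional law $\alpha$ on $[-K,K]$ has variance at least $1/2$. Replace the component $\alpha$ of $\mu$ by $\mathcal Q\alpha$. By Theorem~\ref{thm:bounded} and Proposition~\ref{prop:rules}(a), this costs at most $C_pK$ in the distance $D$.

Let $\mathcal Q\alpha$ have its atoms at $c\pm h$, with smaller mass $q$. Then $4q(1-q)h^2\ge1/2$, so $1/2\le h^2\le K^2$ and $q\ge1/(8K^2)$. Applying \eqref{eq:part} to these atoms, we arrive at a law $\widetilde\mu\ge\pi\Nor(0,1/4)$ with $\pi=\pi(K)>0$ and $D(\mu,\widetilde\mu)\le C$. The first three moments are unchanged, while $R_n$ and the moment of order $3+\epsilon$ increase by at most $C$. Treat $\nu$ in the same way. Theorem~\ref{thm:gauss} and $\Delta_n\le2D$ now give \eqref{eq:upper}.

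\underline{Lower bound.} We may assume $\epsilon\le1$. Fix a coupling, let $g_k=S_k-T_k$, and choose $N=2^J\in(n/2,n]$. For a dyadic block $B\subset\{1,\ldots,N\}$ of length $2\ell$, let $d_B$ be the mean of $g$ over the right half minus its mean over the left half. Then $d_B=\sqrt\ell\,(U-V)$, where
\[
U\overset d=\ell^{-1/2}\sum_kh_kX_k,\qquad h_k=(1-|k-\ell-1|/\ell)_+,
\]
and $V$ is the same weighted sum for the steps of $T$. The weights satisfy $\sum h_k^2\le\ell$ and $\ell/2\le\sum h_k^3\le\ell$.

For small $t$, we have $\log\E e^{itX}=-t^2/2-it^3\E X^3/6+O(|t|^{3+\epsilon})$, and similarly for $\nu$. For $\ell\ge C$, it follows that $|\E e^{iV}|\ge c$ and
\[
\frac{\E e^{iU}}{\E e^{iV}}=\exp\Big(\frac{i\kappa}{6\ell^{3/2}}\sum_kh_k^3+O(\ell^{-(1+\epsilon)/2})\Big).
\]
Therefore
\[
\E|d_B|\ge\sqrt\ell\,|\E e^{iU}-\E e^{iV}|\ge c|\kappa|-C\ell^{-\epsilon/2}.
\]
After increasing $C$, the resulting bound holds for all $\ell$.

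The dyadic martingale differences of $k\mapsto g_k$ are $\pm d_B/2$. The square function inequality for $1<p<\infty$ \citep{Burkholder} gives
\[
\sum_{k\le N}|g_k|^p\ge c\sum_{k\le N}\Big(\sum_{B\ni k}d_B^2\Big)^{p/2}.
\]
For each $k$, Jensen's inequality shows that the $L_p$ norm of $(\sum_{B\ni k}d_B^2)^{1/2}$ is at least $(\sum_{B\ni k}(\E|d_B|)^2)^{1/2}\ge c|\kappa|\sqrt J-C$. This proves the claim.
\end{proof}

\begin{lemma}\label{lem:jumps}
Every standardized law $\mu$ satisfies $R_n(\mu)\le C_p(1+\Delta_n(\mu,\gamma)^p)$.
\end{lemma}

\begin{proof}
Fix a coupling with the Gaussian walk $T$, and let $g_k=S_k-T_k$. Put $b=1/(256(p+3))$, and choose $x_0\ge1$ with $bw(x_0)\ge1$. For $x\ge x_0$, let
\[
m=1\vee\big\lfloor(n/4)\wedge bw(x)\big\rfloor.
\]
Then $c\,(n\wedge w(x))\le m\le bw(x)$. There are at least $n/2$ indices $i$ with $m\le i\le n-m+1$. Attach to each of them the left window $\{i-m,\ldots,i-1\}$ and the right window $\{i,\ldots,i+m-1\}$.

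Let $A_i$ be the event that $|X_i|\ge x$, that $|S_k-S_{i-1}|\le x/8$ on the left window, and that $|S_k-S_i|\le x/8$ on the right window. Independence and Kolmogorov's inequality give $P(A_i)\ge P(|X|\ge x)/2$. Let $B_i$ be the event that $T$ oscillates by more than $x/4$ on the union of the windows. Then
\[
P(B_i)\le2e^{-x^2/(256m)}\le2x^{-p-3}.
\]

On $A_i\setminus B_i$, we have $|g_l-g_k|\ge x/2$ for all $k$ in the left and $l$ in the right window. Hence $|g|\ge x/4$ throughout one of the two windows. If $A_i$ and $A_{i'}$ both occur with $i\ne i'$, then $|i-i'|\ge m$. Each time $k$ thus lies in the windows of at most two indices $i$ for which $A_i$ occurs. Recalling that $g_0=0$, we find
\begin{align*}
\frac1n\sum_{k=1}^nP(|g_k|\ge x/4)&\ge\frac m4\Big(\frac12P(|X|\ge x)-2x^{-p-3}\Big)\\
&\ge c\,(n\wedge w(x))\,P(|X|\ge x)-x^{-p-1}.
\end{align*}
Multiply by $x^{p-1}$ and integrate over $x\ge x_0$. The claim follows because $\int_{x_0}^{y}x^{p-1}(n\wedge w(x))\,dx\ge c\,y^p(n\wedge w(y))$ for $y\ge2x_0$.
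\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
Let $\mu$ be the law of $X$. In view of Lemmas~\ref{lem:two} and~\ref{lem:jumps}, it remains to show that
\begin{equation}\label{eq:discrete}
\sqrt n\,\Was_p(n)\asymp1+\Delta_n(\mu,\gamma)
\end{equation}
for every standardized $\mu$, with constants depending only on $p$.

Let $\overline S$ and $\overline W$ interpolate $S$ and $W$ linearly between the integers. By scaling, $n^{p/2}\Was_p(n)^p$ is the infimum of $n^{-1}\E\int_0^n|\overline S-W|^p$. This is bounded below by a positive constant, since a Brownian path on a unit interval has positive distance from the affine functions. The quantity $n^{-1}\E\int_0^n|W-\overline W|^p$ is a finite constant. Moreover, $\int_0^n|\overline S-\overline W|^p\asymp\sum_{k=1}^n|S_k-W(k)|^p$. Every Gaussian walk extends to a Brownian motion by inserting independent bridges, so \eqref{eq:discrete} follows.
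\end{proof}

\subsection*{Proof of Theorems \ref{thm:criterion} and \ref{thm:rio}: Bounded error}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Assume (i). As $p>1$, some moment of order above three is finite, and $\sup_nR_n(\mu)<\infty$. Lemma~\ref{lem:two} and Proposition~\ref{prop:rules}(d) give $D(\mu,\gamma)<\infty$, which implies (ii). Clearly (ii) implies (iii), and (iii) implies (iv) by \eqref{eq:discrete}.

Under (iv), the sequence $\Delta_n(\mu,\gamma)$ is bounded. Lemma~\ref{lem:jumps} and monotone convergence give the integrability condition in \eqref{eq:criterion}. Lemma~\ref{lem:two} then applies and forces $\E X^3=0$.

For the last statement, put $M_n=n^{-1}\sum_{k\le n}|S_k-W(k)|^p$. Suppose that some sequence of couplings satisfies $P(M_n\le K)\ge c>0$ along a subsequence. Condition the first $n$ steps of both walks on $\{M_n\le K\}$. Time averages of bounded continuous cylinder functions of either step sequence converge in $L_1$ to their means, and this remains true after conditioning. Proposition~\ref{prop:rules}(d) thus gives $D(\mu,\gamma)^p\le K$, so (ii) holds.

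Suppose instead that $\liminf_nM_n<\infty$ with positive probability under one coupling. Pick such an outcome for which the empirical laws of the shifts of both step sequences converge to the product measures. Applying Proposition~\ref{prop:rules}(d) to these deterministic sequences again gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rio}]
Let $m=\lceil(\E|X|^{p+2})^{2/p}\rceil$. The variable $S_m/\sqrt m$ is standardized with vanishing third moment. By Rosenthal's inequality,
\[
\E|S_m/\sqrt m|^{p+2}\le C_p\big(1+m^{-p/2}\E|X|^{p+2}\big)\le C_p.
\]
Lemma~\ref{lem:two} with $\epsilon=p-1$ and Proposition~\ref{prop:rules}(d) give $D(\mu^{*m},\gamma^{*m})\le C_p\sqrt m$. By Proposition~\ref{prop:rules}(b),
\[
D(\mu,\gamma)\le C_p\sqrt m\le C_p(\E|X|^{p+2})^{1/p}.
\]
A nearly optimal stationary coupling has the required property.
\end{proof}

\subsection*{Proof of Proposition \ref{prop:geyser}}

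The assumption bounds $R_n(\mu)+R_n(\nu)$ uniformly in $n$, and gives a finite moment of order above three. If the third moments agree, Lemma~\ref{lem:two} and Proposition~\ref{prop:rules}(d) yield $D(\mu,\nu)<\infty$. If they differ, Lemma~\ref{lem:two} shows that $\Delta_n(\mu,\nu)\to\infty$. \qed

\begin{thebibliography}{99}

\bibitem[Ambrosio et~al.(2008)]{AGS}
Ambrosio, L., Gigli, N., and Savar\'e, G. (2008). \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}. Birkh\"auser, second edition.

\bibitem[Barbour(1990)]{Barbour}
Barbour, A.~D. (1990). Stein's method for diffusion approximations. \emph{Probab. Theory Related Fields}, 84:297--322.

\bibitem[Barrera and Lukkarinen(2023)]{BL}
Barrera, G. and Lukkarinen, J. (2023). Quantitative control of Wasserstein distance between Brownian motion and the Goldstein--Kac telegraph process. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 59. arXiv:2201.00422.

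\bibitem[B\'artfai(1966)]{Bartfai}
B\'artfai, P. (1966). Die Bestimmung der zu einem wiederkehrenden Prozess geh\"orenden Verteilungsfunktion aus den mit Fehlern behafteten Daten einer einzigen Realisation. \emph{Studia Sci. Math. Hungar.}, 1:161--168.

\bibitem[Bobkov(2018)]{Bobkov}
Bobkov, S.~G. (2018). Berry--Esseen bounds and Edgeworth expansions in the central limit theorem for transport distances. \emph{Probab. Theory Related Fields}, 170:229--262.

\bibitem[Bonis(2020)]{Bonis}
Bonis, T. (2020). Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. \emph{Probab. Theory Related Fields}, 178:827--860.

\bibitem[Burkholder(1966)]{Burkholder}
Burkholder, D.~L. (1966). Martingale transforms. \emph{Ann. Math. Statist.}, 37:1494--1504.

\bibitem[Chatterjee(2012)]{Chatterjee}
Chatterjee, S. (2012). A new approach to strong embeddings. \emph{Probab. Theory Related Fields}, 152:231--264.

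\bibitem[Coutin and Decreusefond(2020)]{CD}
Coutin, L. and Decreusefond, L. (2020). Donsker's theorem in Wasserstein-1 distance. \emph{Electron. Commun. Probab.}, 25. arXiv:1904.07045.

\bibitem[Koml\'os et~al.(1975, 1976)]{KMT}
Koml\'os, J., Major, P., and Tusn\'ady, G. (1975, 1976). An approximation of partial sums of independent RV's, and the sample DF. I, II. \emph{Z. Wahrsch. Verw. Gebiete}, 32:111--131 and 34:33--58.

\bibitem[McDonald(1979)]{McDonald}
McDonald, D. (1979). On local limit theorems for integer-valued random variables. \emph{Theory Probab. Appl.}, 24:613--619.

\bibitem[Rio(2009)]{Rio}
Rio, E. (2009). Upper bounds for minimal distances in the central limit theorem. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 45:802--817.

\bibitem[Sakhanenko(1985)]{Sakhanenko}
Sakhanenko, A.~I. (1985). Estimates in an invariance principle. \emph{Trudy Inst. Mat. (Novosibirsk)}, 5:27--44.

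\bibitem[Schmidt(1977)]{Schmidt}
Schmidt, K. (1977). \emph{Cocycles on Ergodic Transformation Groups}. Macmillan of India.

\bibitem[Szeg\H{o}(1975)]{Szego}
Szeg\H{o}, G. (1975). \emph{Orthogonal Polynomials}. American Mathematical Society, fourth edition.

\bibitem[Vatutin and Mikhailov(1982)]{VM}
Vatutin, V.~A. and Mikhailov, V.~G. (1982). Limit theorems for the number of empty cells in an equiprobable scheme for group allocation of particles. \emph{Theory Probab. Appl.}, 27:734--743.

\end{thebibliography}
\end{document}
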